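\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\arccosh}{arccosh}

\title{\bf Non simple concentration for the constant mean curvature problem in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study closed embedded surfaces with large constant mean curvature $\lambda$ and diameter $O(1/\lambda)$ in a Riemannian three-manifold. Let $p$ be a non degenerate critical point of the scalar curvature at which the Hessian has simple eigenvalues. We prove that Alexandrov's theorem holds for such surfaces near $p$ if and only if $p$ is a local maximum. At all other such points there are clusters of arbitrarily many spheres joined by catenoidal necks. If two eigenvalues are positive, every genus occurs. Hence, for an open and dense set of metrics on any closed three-manifold, embedded constant mean curvature surfaces of any given genus exist for all large $\lambda$. The same proof gives a sufficient condition, valid in every genus, for Yau's problem on closed surfaces of prescribed mean curvature in $\R^3$. No symmetry is assumed.

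\medskip
\noindent{\bf AMS subject classification:} 53A10, 53C42, 35B44.
\end{abstract}

\tableofcontents

\section{Introduction and statement of the results}

Alexandrov \cite{Al} proved that a closed connected embedded surface of constant mean curvature in $\R^3$ is a round sphere. Small balls of a Riemannian manifold are almost Euclidean, which raises the following question. Must a small embedded surface of large constant mean curvature be a perturbed geodesic sphere, and if not, which genera occur? A companion question is Problem 59 in Yau's list \cite{Yau}. It asks for conditions under which a function on $\R^3$ is the mean curvature of a closed surface of prescribed genus.

Both questions concern the problem
$$
(\mathcal P_\lambda)\qquad H_\Sigma=\lambda h\ \mbox{ on }\Sigma,\qquad \Sigma\subset M\ \mbox{ closed, connected and embedded},
$$
where $(M,g)$ is a smooth Riemannian three-manifold, $h$ is a smooth positive function and $\lambda$ is large. Our surfaces lie in small balls, so they bound a domain. The mean curvature is taken with respect to the outer normal, and equals $2$ for the unit sphere of $\R^3$.

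For $h\equiv1$, Ye \cite{Ye} found solutions close to geodesic spheres at each non degenerate critical point of the scalar curvature. Pacard and Xu \cite{PX} treated degenerate metrics, and Laurain \cite{La} showed that small solutions of genus zero with controlled area can concentrate only at critical points. Butscher and Mazzeo \cite{BM} constructed chains of spheres in axially symmetric metrics, so Alexandrov's theorem can fail in small balls. Without symmetry, the closest result we know of is in Zolotareva's thesis \cite{Zo}, where two spheres are joined near a critical point of the scalar curvature. All these surfaces have genus zero. Tori around closed geodesics were found by Mazzeo and Pacard \cite{MP}. The min-max theory of Zhou and Zhu \cite{ZZ} gives existence in great generality but does not prescribe the genus.

For Yau's problem, spheres were obtained by Treibergs and Wei \cite{TW} and by Caldiroli and Musina \cite{CMi}, and axially symmetric chains by Butscher \cite{Bu}. Positive genus is known for special functions: see the slowly rotating drops of Kapouleas \cite{Ka} and the tori of Caldiroli and Musso \cite{CMu}. We know of no earlier construction of every genus for a general metric or a general $h$. Nor do we know of an earlier rigidity theorem near maxima of the scalar curvature that is free of assumptions on topology and stability.

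We treat two cases together. Given a point $p$, we put $r:=2/(\lambda h(p))$ and define a potential $K$ and a small parameter $\e$ as follows:
$$
\mbox{(A)}\quad h\equiv1,\quad K:=\tfrac1{10}\Scal_g,\quad \e:=r^4;\qquad\qquad
\mbox{(B)}\quad h\mbox{ arbitrary},\quad K:=2\log h,\quad \e:=r^2 .
$$
When $p$ is a critical point of $K$, we write $Q:=D^2K(p)$. Its eigenvalues are $q_1\ge q_2\ge q_3$, and $V_+$ is the sum of its positive eigenspaces. If $Q$ is invertible, there is a solution $\Sigma^0_\lambda$ close to the geodesic sphere of radius $r$ about $p$. In case (A) it is Ye's sphere, and its construction is recalled in Section \ref{s:spheres}.

Our first result locates all solutions of diameter $O(1/\lambda)$.

\begin{thm}\label{t:1}
Let $\Sigma_\lambda$ solve $(\mathcal P_\lambda)$ along a sequence $\lambda\to\infty$. Assume that $\Sigma_\lambda$ converges to a point $p$ and that $\lambda\diam\Sigma_\lambda$ is bounded. Then:
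\begin{itemize}
\item[(i)] $p$ is a critical point of $K$.
\item[(ii)] If $p$ is non degenerate, then along a subsequence $r^{-1}\exp_p^{-1}(\Sigma_\lambda)$ converges to a finite union of unit spheres that bound disjoint open balls and have their centers in $V_+$.
\item[(iii)] If $p$ is a non degenerate local maximum, then $\Sigma_\lambda=\Sigma_\lambda^0$ for large $\lambda$.
\end{itemize}
\end{thm}

Thus concentration at a local maximum is always \emph{simple}. At the other critical points it need not be. Let $\Gamma$ be a connected graph with vertices $1,\dots,N$ and edge set $E$. For $\xi\in(T_pM)^N$ and $\omega\in\R^E$ consider the Kirchhoff--Routh type functional
\begin{equation}\label{F}
\FF_\Gamma(\xi,\omega):=\frac12\sum_{i=1}^N Q(\xi_i,\xi_i)-\frac12\sum_{\{i,j\}\in E}\omega_{ij}\big(|\xi_i-\xi_j|^2-4\big).
\end{equation}
We call a critical point $(\bar\xi,\bar\omega)$ \emph{admissible} if all $\bar\omega_{ij}$ are positive and $|\bar\xi_i-\bar\xi_j|>2$ whenever $i\ne j$ and $\{i,j\}\notin E$.

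\begin{thm}\label{t:2}
Let $p$ be a critical point of $K$, and let $(\bar\xi,\bar\omega)$ be a non degenerate admissible critical point of $\FF_\Gamma$. Then for every large $\lambda$ the problem $(\mathcal P_\lambda)$ has a solution $\Sigma_\lambda$ of genus $|E|-N+1$, and
$$
r^{-1}\exp_p^{-1}(\Sigma_\lambda)\longrightarrow\bigcup_{i=1}^N\partial B_1(\bar\xi_i)\qquad\mbox{as }\lambda\to\infty .
$$
The convergence holds in the Hausdorff sense, and smoothly with multiplicity one away from the contact points.
\end{thm}

The critical points of \eqref{F} that we need can be written down explicitly. This leads to the following consequences.

\begin{cor}\label{c:1}
Let $p$ be a non degenerate critical point of $K$.
\begin{itemize}
\item[(i)] If $q_1>\max(0,q_2)$, then for every $k\ge2$ and all large $\lambda$ there is a solution of genus zero close to a chain of $k$ spheres of radius $r$ at $p$.
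\item[(ii)] If $q_1>q_2>\max(0,q_3)$, then for every $\gamma\ge0$ and all large $\lambda$ there is a solution of genus $\gamma$ close to a cluster of $2\gamma+2$ spheres of radius $r$ at $p$.
\end{itemize}
\end{cor}

We say that the \emph{Alexandrov property} holds at $p$ if $p$ has a neighborhood $U$ such that, for every $D>0$ and all $\lambda\ge\lambda_0(D)$, no solution other than $\Sigma^0_\lambda$ lies in $U$ and has diameter at most $D/\lambda$.

\begin{cor}\label{c:2}
Let $p$ be a non degenerate critical point of $K$ such that $Q$ has simple eigenvalues. The Alexandrov property holds at $p$ if and only if $p$ is a local maximum of $K$.
\end{cor}

\begin{cor}\label{c:3}
Every closed three-manifold carries a $C^\infty$-open and dense set of metrics with the following property. For every $\gamma\ge0$ and every $\lambda\ge\lambda_0(g,\gamma)$ there is a closed connected embedded surface of genus $\gamma$ and constant mean curvature $\lambda$.
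\end{cor}

\begin{cor}\label{c:4}
Let $h$ be a smooth positive function on $\R^3$. Assume that $h$ has a local minimum at which its Hessian has three distinct positive eigenvalues. Then for every $\gamma\ge0$ and all large $\lambda$, the function $\lambda h$ is the mean curvature of a closed connected embedded surface of genus $\gamma$.
\end{cor}

\begin{remark}
The threshold for $\lambda$ depends on the genus. Corollary \ref{c:4} is a sufficient condition in Yau's problem, not a characterization. Theorem \ref{t:1} says nothing about solutions whose diameter is much larger than $1/\lambda$. When $Q$ has exactly one positive eigenvalue, Theorem \ref{t:1}(ii) shows that every cluster is collinear.
\end{remark}

The mechanism behind Theorem \ref{t:2} is taken from the work of Ahmedou and Ben Ayed \cite{ABA} on the Nirenberg problem on half spheres. They observed that, at a critical point which is not a local maximum, the force exerted by the Hessian on nearby bubbles can cancel their mutual interaction. The resulting clusters correspond to non degenerate critical points of a Kirchhoff--Routh type function. In our setting the bubbles are spheres and they interact only through necks. A neck behaves like a taut cable of fixed length. The pair potential of \cite{ABA} is therefore replaced by constraints, whose multipliers $\omega_{ij}$ are the sizes of the necks. Cycles of cables then produce genus.

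Several other ideas are borrowed. Force balancing on a graph of spheres goes back to Kapouleas \cite{Ka}, and the role of $\nabla\Scal$ as a force to \cite{Ye,BM}. The weighted analysis on necks is in the spirit of \cite{MPP}. The compactness lemma of the appendix adapts an argument of Montiel and Ros \cite{MR}, as developed for almost constant mean curvature by Ciraolo and Maggi \cite{CM} and by Julin and Niinikoski \cite{JN}. Apart from standard elliptic theory and three classical facts stated where they are used, the proofs are self-contained.

Section 2 builds the approximate solutions and reduces the problem to finite dimensions. Section 3 computes the forces, first for the approximate solutions and then for arbitrary solutions. Section 4 studies $\FF_\Gamma$, and Section 5 proves the results above. The appendix contains the facts about Jacobi fields and the compactness lemma.

\section{Variational framework and preliminaries}

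After multiplying $h$ by a constant we may assume $h(p)=1$, so that $r=2/\lambda$. A smooth orthonormal frame near $p$ identifies the tangent spaces with $\R^3$. We work in the chart $X\mapsto\exp_{p_r}(rX)$, where $p_r\to p$. Except in Section \ref{s:arb} and in the proof of Theorem \ref{t:1}, we take $p_r=p$.

Let $g_r$ be the pull-back of $r^{-2}g$ and $h_r$ the pull-back of $h$. As $r\to0$, the metric $g_r$ tends to the Euclidean metric and $h_r$ tends to $1$ in $C^\infty_{loc}$. Solutions of $(\mathcal P_\lambda)$ are the critical points of $|\partial\Omega|-2\int_\Omega h_r$. The gradient of this functional at $\Sigma=\partial\Omega$ is
$$
\HH(\Sigma):=H_{g_r}(\Sigma)-2h_r .
$$
Let $\Sigma_\varphi$ be the normal graph of a function $\varphi$ over $\Sigma$. Then
\begin{equation}\label{lin}
\HH(\Sigma_\varphi)=\HH(\Sigma)-L\varphi+\mathcal N(\varphi),\qquad L:=\Delta_\Sigma+|A|^2+\Ric(\nu,\nu)+2\partial_\nu h_r ,
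\end{equation}
where $\mathcal N$ vanishes to second order at $0$. From now on $x$ denotes a point of the unit sphere $\Sp$, and $\Delta$ is the Laplacian of $\Sp$.

\subsection{The isolated spheres}\label{s:spheres}

The next lemma is a version of the reduction in \cite{Ye,PX}. On $T_qM$ consider the metric $g_{q,r}(X):=(\exp_q^*g)(rX)$ and the function $h_{q,r}(X):=h(\exp_q rX)$. Both are smooth in $(q,r)$ for small $r$ of either sign.

\begin{lem}\label{l:sph}
For $(q,r)$ near $(p,0)$ there is a unique small pair $(w,F)$, with $w$ orthogonal to the linear functions on $\Sp$ and $F\in\R^3$, such that the surface $\{(h(q)^{-1}+w(x))x\}$ satisfies
$$
H_{g_{q,r}}-2h_{q,r}=F\cdot x .
$$
This pair is smooth in $(q,r)$ and vanishes at $r=0$. Moreover, for a smooth function $G$,
\begin{equation}\label{force}
F(q,r)=-\frac{\e}{r}\big(\nabla K(q)+r^2G(q,r)\big).
\end{equation}
\end{lem}

\begin{proof}
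At $r=0$ the linearized map is $(w,F)\mapsto-h(q)^2(\Delta+2)w-F\cdot x$. It is invertible, so the implicit function theorem applies. The antipodal map exchanges the data for $r$ and for $-r$. By uniqueness, $F$ is odd in $r$.

In case (B), the terms of order $r$ give $F=-2r\nabla h(q)/h(q)+O(r^2)$. In case (A) we use the classical expansion \cite{GV} of the mean curvature of the unit sphere for $g_{q,r}$:
$$
2-\frac{r^2}{3}\Ric(x,x)-\frac{r^3}{4}(\nabla_x\Ric)(x,x)+O(r^4).
$$
It shows that $w=O(r^2)$. Hence all terms containing $w$, other than $-(\Delta+2)w$, are $O(r^4)$. The contracted Bianchi identity gives $\int_{\Sp}(\nabla_x\Ric)(x,x)\,x=\frac{8\pi}{15}\nabla\Scal$. Multiplying the equation by $x$ and integrating, we find $F=-\frac{r^3}{10}\nabla\Scal(q)+O(r^4)$.

In both cases \eqref{force} follows, because $F$ is smooth and odd in $r$.
\end{proof}

For bounded $\xi\in\R^3$ take $q=\exp_{p_r}(r\xi)$. Let $S_\xi$ be the surface of Lemma \ref{l:sph}, seen in our chart, and put $F_r(\xi):=F(q,r)$. The parametrization of $S_\xi$ by $\Sp$ converges to $x\mapsto\xi+x$, smoothly in $(\xi,x)$, and
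$$
\HH(S_\xi)=F_r(\xi)\cdot x .
$$
If $p_r=p$ is a critical point of $K$, then \eqref{force} gives
\begin{equation}\label{forceQ}
\e^{-1}F_r(\xi)\longrightarrow-Q\xi\qquad\mbox{in }C^1_{loc}(\R^3).
\end{equation}
If $Q$ is invertible and $r$ is small, $F_r$ therefore has exactly one zero in any fixed ball about the origin. The corresponding sphere is $\Sigma^0_\lambda$.

\subsection{The approximate solutions}\label{s:approx}

Let $(\bar\xi,\bar\omega)$ be as in Theorem \ref{t:2}. The equations for a critical point of $\FF_\Gamma$ are $|\xi_i-\xi_j|=2$ for $\{i,j\}\in E$, together with
\begin{equation}\label{bal}
\partial_{\xi_i}\FF_\Gamma=Q\xi_i-\sum_{j:\{i,j\}\in E}\omega_{ij}(\xi_i-\xi_j)=0 .
\end{equation}
Non degeneracy has two consequences. First, the length constraints have independent differentials, so near $\bar\xi$ they define a manifold $\mathcal C$ of dimension $3N-|E|$. Second, the map
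$$
\partial_\xi\FF_\Gamma:\mathcal C\times\R^E\to\R^{3N}
$$
is a local diffeomorphism at $(\bar\xi,\bar\omega)$. We fix a small closed ball $\mathcal O\subset\mathcal C\times(0,\infty)^E$ about this point on which the map is a diffeomorphism. We also fix a smooth retraction $\Pi$ of a neighborhood of $\bar\xi$ onto $\mathcal C$, and we put
$$
\rho_0:=1/20,\qquad \delta:=2/3 .
$$

\emph{Coordinates at an edge.} Let $e=\{i,j\}\in E$ with $i<j$. Let $\xi$ be near $\bar\xi$ and let $x_e\in\Sp$ be near $(\bar\xi_j-\bar\xi_i)/2$. Denote by $P_e$ the point of $S_{\xi_i}$ with parameter $x_e$. Choose affine coordinates $(y,z)\in\R^2\times\R$ centered at $P_e$ and orthonormal for $g_r(P_e)$, with $\partial_z$ the outer normal of $S_{\xi_i}$. We take them to depend smoothly on all the data.

Over $|y|\le3\rho_0$, the facing parts of $S_{\xi_i}$ and $S_{\xi_j}$ are graphs $z=f_-(y)$ and $z=f_+(y)$. We have $f_-(0)=0$ and $\nabla f_-(0)=0$, and we set
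$$
\ell_e:=f_+(0),\qquad s_e:=\nabla f_+(0).
$$
For $r=0$, the pair $(\ell_e,s_e)$ vanishes exactly when $|\xi_i-\xi_j|=2$ and $x_e=(\xi_j-\xi_i)/2$. At such a point $d\ell_e=d|\xi_i-\xi_j|$, and $\partial s_e/\partial x_e$ is invertible. Hence the map
\begin{equation}\label{par}
(\xi,(x_e))\longmapsto(\Pi\xi,(\ell_e),(s_e))
\end{equation}
is a local diffeomorphism for $r=0$. It remains one, on a fixed neighborhood, for small $r$. We shrink $\mathcal O$ accordingly.

\emph{The parameters.} For a constant $m_0$ to be chosen later, let
$$
\Theta=(\xi^\circ,\omega,m,\sigma)\in\mathcal M:=\mathcal O\times[-m_0,m_0]^{2|E|}\times[-1,1]^{2|E|},
$$
where $m=(m_e^\pm)$ and $\sigma_e\in\R^2$. Put $a_e:=\frac43\e\omega_e$. We determine $\xi$ and $(x_e)$ through \eqref{par} by
$$
\Pi\xi=\xi^\circ,\qquad \ell_e=2a_e\log\frac2{a_e}+\e(m_e^-+m_e^+),\qquad s_e=\e a_e^{\delta-1}\sigma_e .
$$
Then $\xi-\xi^\circ\to0$ as $r\to0$, and $|s_e|\le C\e^\delta$. Constants may depend on $m_0$, but not on $r$ or $\Theta$.

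\emph{The necks.} We drop the index $e$. For $|y|\ge a$ define
\begin{equation}\label{w}
w_\pm(y):=\e m^\pm+a\log\frac2a-a\arccosh\frac{|y|}a=\e m^\pm-a\log|y|+O\Big(\frac{a^3}{|y|^2}\Big).
\end{equation}
Let $\chi$ be a radial cutoff equal to $1$ for $|y|\le\rho_0$ and to $0$ for $|y|\ge2\rho_0$. Let $\eta$ be a cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Both take values in $[0,1]$. We replace the graphs of $f_\pm$ by the two sheets
\begin{equation}\label{sheets}
z=\eta\Big(\frac{|y|}a\Big)f_-+\chi w_-,\qquad\quad z=\ell+\eta\Big(\frac{|y|}a\Big)(f_+-\ell)-\chi w_+,\qquad a\le|y|\le3\rho_0 .
\end{equation}
For $|y|\le2a$ these sheets form the catenoid $|y|=a\cosh((z-z_0)/a)$, where $z_0=a\log(2/a)+\e m^-$.

The directions from one center to its neighbors make angles of at least $\pi/3$ with each other. So the modifications at different edges take place in disjoint regions. The result is a smooth closed connected surface $\Sigma=\Sigma(\Theta)$ of genus $|E|-N+1$.

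Let $\rho:=|y|$ on the necks $\{|y|\le\rho_0\}$ and $\rho:=\rho_0$ elsewhere. Near each point $P$, the surface $\Sigma$ dilated by $1/\rho(P)$ is a graph with uniformly bounded derivatives. Let $|\varphi|_{k,P}$ be the $C^{k,1/2}$ norm of $\varphi$ on a ball of small fixed radius about $P$ in this dilated surface. We use the norms
$$
\|\varphi\|_*:=\sup_P\rho^{-\delta}|\varphi|_{2,P},\qquad\|f\|_{**}:=\sup_P\rho^{2-\delta}|f|_{0,P}.
$$
By scaling, $|\mathcal N(\varphi)|_{0,P}\le C\rho^{-3}|\varphi|_{2,P}^2$ when $|\varphi|_{2,P}/\rho$ is small, and similarly for differences. Since $\rho\ge c\e$, it follows that
\begin{equation}\label{quad}
\|\mathcal N(\varphi)-\mathcal N(\psi)\|_{**}\le C\e^{\delta-1}(\|\varphi\|_*+\|\psi\|_*)\|\varphi-\psi\|_*
\end{equation}
whenever $\|\varphi\|_*,\|\psi\|_*\le c\e^{1-\delta}$.

\begin{lem}\label{l:err}
We have $\|\HH(\Sigma)\|_{**}\le C\e$.
\end{lem}

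\begin{proof}
Outside the necks, $\Sigma$ is $O(\e)$-close in $C^\infty$ to the spheres $S_{\xi_i}$. On these spheres $\HH=O(\e)$ by \eqref{forceQ}.

On the region $|y|\le3a$ we dilate by $1/a$. The surface then differs from the unit catenoid by $O(|s|+a)$, and the metric differs from the Euclidean one by $O(\e|\log\e|)$. Hence $a\HH=O(\e^\delta)$ there.

On $3a\le|y|\le\rho_0$ each sheet is the graph of $f+v$, where $f=f_\pm$ and $v=\mp w_\pm$. We have
$$
|v|\le C\e|\log\rho|,\qquad|\nabla^kv|\le C\e\rho^{-k}\ \ (k\ge1),\qquad |f|+|\nabla f|\le C(\rho+\e^\delta).
$$
For the graph of a function $u$, we can write $\HH=\mathcal A^{kl}(y,u,\nabla u)u_{kl}+\mathcal B(y,u,\nabla u)$ with uniformly smooth coefficients. The graph of $f$ has $\HH=O(\e)$. The graph of $v$ is a Euclidean minimal surface, so $\mathcal A^{kl}(0,0,\nabla v)v_{kl}=0$. Subtracting these two relations gives
$$
|\HH(\Sigma)|\le C\e+C\big(\rho+|f|+|v|+|\nabla f|\big)|\nabla^2v|+C(|v|+|\nabla v|)\le C\Big(\frac\e\rho+\frac{\e^{1+\delta}}{\rho^2}\Big).
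$$
The scaled derivatives satisfy the same bound. Multiplying by $\rho^{2-\delta}$ and using $\rho\ge c\e$ proves the lemma.
\end{proof}

\subsection{Finite dimensional reduction}

We use three families of compactly supported functions on $\Sigma$.

\emph{On the spheres.} Fix a smooth function $\zeta_i\ge0$ on $\Sp$, not identically zero, whose support stays at distance at least $1/4$ from the directions of the edges at $i$. The matrix $B_i:=\int_{\Sp}\zeta_i\,x\otimes x$ is positive definite. We regard $\zeta_i\,x$ as a function on $S_{\xi_i}\cap\Sigma$.

\emph{On the sheets.} Near a point $n\in\Sp$, let $y$ be the orthogonal projection onto $n^\perp$. Put $\chi_n:=\chi(y)\,x\cdot n$ near $n$, extended by zero. Since $(\Delta+2)(x\cdot n)=0$, the function $(\Delta+2)\chi_n$ is a radial function of $y$ supported in $\rho_0\le|y|\le2\rho_0$. Let $Y_e^\pm$ be this function of $y$, placed on the corresponding sheet \eqref{sheets}.

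\emph{On the catenoids.} Let $\mathsf C$ be the unit catenoid. Denote by $\nu=(\nu',\nu_3)$ its normal pointing away from the axis, by $L_{\mathsf C}$ its Jacobi operator, and by $\mathcal J$ the four dimensional space of Jacobi fields in Lemma \ref{l:jac}. Fix a smooth rotationally symmetric function $\zeta_0\ge0$, not identically zero, supported in $\{|y|<2\}$. We identify the part $|y|<2a_e$ of the neck $e$ with a part of $\mathsf C$ by dilation.

For $b_i\in\R^3$, $c_e^\pm\in\R$ and $\beta_e\in\R^2$, set
$$
\mathcal Y(b,c,\beta):=\sum_i\zeta_i\,b_i\cdot x+\sum_{e,\pm}c_e^\pm Y_e^\pm+\sum_e a_e^{\delta-2}\zeta_0\,\beta_e\cdot\nu' .
$$
On $\varphi$ we impose the conditions
\begin{equation}\label{V0}
\int_{\Sp}\zeta_i\varphi\,x=0\ \mbox{ on each sphere},\qquad\int_{\mathsf C}\zeta_0\varphi Z=0\ \mbox{ on each neck, for all }Z\in\mathcal J .
\end{equation}
There are $3N+4|E|$ independent conditions and the same number of multipliers.

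\begin{pro}\label{p:lin}
Let $r$ be small and $\Theta\in\mathcal M$. For each $f\in C^{0,1/2}(\Sigma)$ there is a unique $(\varphi,b,c,\beta)$ satisfying \eqref{V0} and
$$
L\varphi+\mathcal Y(b,c,\beta)=f .
$$
Moreover $\|\varphi\|_*+|b|+|c|+|\beta|\le C\|f\|_{**}$.
\end{pro}

\begin{proof}
The operator $L$ has index zero. By the count above, so does the augmented problem. It is therefore enough to prove the estimate. Suppose that it fails along a sequence $r\to0$, normalized by $\|\varphi\|_*+|b|+|c|+|\beta|=1$, with $\|f\|_{**}\to0$. We pass to subsequences freely.

On the $i$-th sphere we obtain a limit $\tilde\varphi$, defined on $\Sp$ minus the contact directions $n$. It satisfies $|\tilde\varphi|\le C|y|^\delta$ near each $n$. Let $\tilde b$ and $\tilde c_n$ be the limits of the multipliers. The function $\psi:=\tilde\varphi+\sum_n\tilde c_n\chi_n$ is bounded and solves
$$
(\Delta+2)\psi=-\zeta_i\,\tilde b\cdot x,
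$$
so its singularities are removable. Testing with $x$ gives $B_i\tilde b=0$. Thus $\tilde b=0$ and $\psi$ is a linear function. By \eqref{V0}, $\psi=0$. Finally $\tilde c_n=\psi(n)=0$, and so $\tilde\varphi=0$.

On a neck dilated by $1/a$, the functions $a^{-\delta}\varphi$ converge to a solution of $L_{\mathsf C}\hat\varphi+\zeta_0\,\tilde\beta\cdot\nu'=0$. It satisfies $|\hat\varphi|+|y||\nabla\hat\varphi|\le C|y|^\delta$. We test with $\nu'=y/|y|^2$. The boundary terms on $|y|=R$ are $O(R^{\delta-1})$, so $\tilde\beta=0$. Lemma \ref{l:jac} and \eqref{V0} then give $\hat\varphi=0$.

All the multipliers thus tend to zero. By the Schauder estimates, $\sup\rho^{-\delta}|\varphi|$ stays bounded below. By the last two paragraphs, the supremum is attained at points where $\rho\to0$ and $\rho/\e\to\infty$. Dilating by $1/\rho$ at these points, we obtain a nonzero harmonic function on $\R^2\setminus\{0\}$ bounded by $C|y|^\delta$. No such function exists, because $0<\delta<1$.
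\end{proof}

\begin{pro}\label{p:red}
For small $r$ and all $\Theta\in\mathcal M$ there is $(\varphi,b,c,\beta)$ satisfying \eqref{V0} and
\begin{equation}\label{red}
\HH(\Sigma_\varphi)=\mathcal Y(b,c,\beta),\qquad\|\varphi\|_*+|b|+|c|+|\beta|\le C\e .
\end{equation}
The multipliers are continuous in $\Theta$, and $\Sigma_\varphi$ is embedded.
\end{pro}

\begin{proof}
By \eqref{lin}, the equation reads $L\varphi+\mathcal Y=\HH(\Sigma)+\mathcal N(\varphi)$. Lemma \ref{l:err}, Proposition \ref{p:lin} and \eqref{quad} turn it into a fixed point problem on a ball of radius $C\e$, with contraction constant $O(\e^\delta)$. For fixed $r$, nearby surfaces $\Sigma(\Theta)$ can be identified by diffeomorphisms depending smoothly on $\Theta$. The data of the fixed point problem then vary continuously, and so does its solution.

It remains to prove embeddedness. Since $|\varphi|_{2,P}/\rho\le C\e^\delta$, the surface $\Sigma_\varphi$ is a small perturbation of $\Sigma$ at each scale. It is embedded near the waists and outside the necks, so we only need to separate the two sheets over $2a\le|y|\le\rho_0$. On this region
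$$
f_+-\ell-f_-\ge s\cdot y+\tfrac12|y|^2\ge\tfrac14|y|^2-|s|^2,\qquad|s|^2=O(\e^{4/3}).
$$
The vertical distance between the sheets \eqref{sheets} equals $2a\arccosh(|y|/a)+\eta\,(f_+-\ell-f_-)$. It is therefore at least $c(\e+|y|^2)$. The perturbation moves each sheet by at most $C\e|y|^{2/3}\le C\e^{1/3}(\e+|y|^2)$, so the sheets stay disjoint.
\end{proof}

\section{Asymptotic expansion of the gradient}

\subsection{Expansion along the approximate clusters}

\begin{pro}\label{p:exp}
There are a constant $c_0>0$ and continuous functions $R_e^\pm$ on $\mathcal O$, all independent of $m_0$, with the following property. As $r\to0$, the multipliers in \eqref{red} satisfy, uniformly on $\mathcal M$,
\begin{align*}
\e^{-1}B_ib_i&\longrightarrow-\tfrac{4\pi}3\,\partial_{\xi_i}\FF_\Gamma(\xi^\circ,\omega),\\
\e^{-1}c_e^\pm&\longrightarrow R_e^\pm(\xi^\circ,\omega)-m_e^\pm,\\
\e^{-1}\beta_e&\longrightarrow c_0\,\sigma_e .
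\end{align*}
\end{pro}

\begin{proof}
It suffices to identify the limits along sequences $r\to0$ for which $\Theta$ and $\e^{-1}(b,c,\beta)$ converge. We denote the limit of the latter by $(\tilde b,\tilde c,\tilde\beta)$. By \eqref{quad}, $\|\mathcal N(\varphi)\|_{**}=O(\e^{1+\delta})$, so this term disappears in the limit.

\emph{The spheres.} Fix $i$. For each neighbor $j$ put $n_j:=(\xi_j^\circ-\xi_i^\circ)/2$ and $\alpha_j:=\frac43\omega_{ij}$. Let $m_j$ and $\tilde c_j$ be the parameter and the multiplier of the sheet that lies on the $i$-th sphere. By \eqref{w} and \eqref{sheets}, away from the points $n_j$ the surface $\Sigma$ is a normal graph over $S_{\xi_i}$ of height $\e(W+o(1))$, where
$$
W=\sum_j\chi_{n_j}\,(m_j-\alpha_j\log|y|).
$$
With \eqref{forceQ} this gives $\e^{-1}\HH(\Sigma)\to-Q\xi_i^\circ\cdot x-(\Delta+2)W$.

Let $\tilde\varphi$ be a limit of $\varphi/\e$, and put $\psi:=\tilde\varphi+W+\sum_j\tilde c_j\chi_{n_j}$. Since $\tilde\varphi=O(|y|^\delta)$ near $n_j$, we have
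\begin{equation}\label{reg}
\psi=-\alpha_j\log|y|+m_j+\tilde c_j+o(1)\qquad\mbox{at }n_j .
\end{equation}
Passing to the limit in \eqref{red} and \eqref{V0}, we obtain in the sense of distributions on $\Sp$
\begin{equation}\label{psi}
-(\Delta+2)\psi=(Q\xi^\circ_i+\zeta_i\tilde b_i)\cdot x+2\pi\sum_j\alpha_j\delta_{n_j},\qquad\int_{\Sp}\zeta_i\psi\,x=0 .
\end{equation}
Testing with $x$ yields
$$
0=\frac{4\pi}3Q\xi_i^\circ+B_i\tilde b_i+\frac{4\pi}3\sum_j\omega_{ij}(\xi^\circ_j-\xi^\circ_i).
$$
By \eqref{bal}, this is the first assertion.

With this value of $\tilde b_i$, problem \eqref{psi} has a unique solution, which depends only on $(\xi^\circ,\omega)$. Let $R_j$ be the limit of $\psi+\alpha_j\log|y|$ at $n_j$. It is continuous in $(\xi^\circ,\omega)$, as one sees by subtracting the logarithmic singularities from $\psi$. Then \eqref{reg} gives $\tilde c_j=R_j-m_j$, which is the second assertion.

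\emph{The necks.} Dilate a neck by $1/a$ about its center, and keep the name $y$ for the dilated variable. On compact sets the surface is obtained from $\mathsf C$ by a vertical displacement. This displacement is $\eta(|y|)\,s\cdot y+O(a)$ on the upper half and $O(a)$ on the lower half. The dilated metric is Euclidean up to $O(\e|\log\e|)$. Since $s=\e a^{\delta-1}\sigma$, we get
$$
\e^{-1}a^{2-\delta}\HH(\Sigma)\longrightarrow-L_{\mathsf C}W_\sigma,
$$
where $W_\sigma:=\nu_3\,\eta(|y|)\,\sigma\cdot y$ on the upper half and $W_\sigma:=0$ on the lower half.

Any limit $\hat\varphi$ of $\varphi/(\e a^\delta)$ therefore satisfies
$$
\zeta_0\,\tilde\beta\cdot\nu'=-L_{\mathsf C}(W_\sigma+\hat\varphi),\qquad|\hat\varphi|+|y||\nabla\hat\varphi|\le C|y|^\delta .
$$
We multiply by $\nu_k=y_k/|y|^2$, for $k=1,2$, and integrate over $|y|\le R$. The boundary terms coming from $\hat\varphi$ tend to zero as $R\to\infty$. On the upper end $\nu_3\to-1$, so
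$$
\tilde\beta_k\int_{\mathsf C}\zeta_0\nu_k^2=\lim_{R\to\infty}\int_{|y|=R}\big(W_\sigma\,\partial_{|y|}\nu_k-\nu_k\,\partial_{|y|}W_\sigma\big)=2\pi\sigma_k .
$$
This proves the third assertion.
\end{proof}

\subsection{Expansion along arbitrary solutions}\label{s:arb}

Now let $\Sigma_r=\partial\Omega_r$ be any sequence of closed embedded surfaces, contained in a fixed ball of the chart, with $\HH(\Sigma_r)=0$ and $r\to0$. By Lemma \ref{l:comp}, a subsequence converges to a union of unit spheres with centers $\xi_1,\dots,\xi_N$. We know nothing about the topology of $\Sigma_r$ near the contact points. Nevertheless, the next proposition shows that a contact can only pull a sphere toward its neighbor.

We say that a vector $v$ is \emph{sustained at $\xi_i$} if there are numbers $\kappa\ge0$ and $\alpha_j\ge0$ for $j\ne i$, not all zero, such that
\begin{equation}\label{sus}
\kappa v=\sum_{j\ne i}\alpha_j(\xi_i-\xi_j).
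\end{equation}

\begin{pro}\label{p:arb}
For each $i$ there are points $\xi^r\to\xi_i$ with the following properties.
\begin{itemize}
\item[(i)] If $F_r(\xi^r)\ne0$ and $-F_r(\xi^r)/|F_r(\xi^r)|\to v$, then $v$ is sustained at $\xi_i$.
\item[(ii)] If $N=1$, then $\Sigma_r=S_{\xi^r}$ and $F_r(\xi^r)=0$ for small $r$.
\end{itemize}
\end{pro}

\begin{proof}
For each $j$ with $|\xi_j-\xi_i|=2$, put $n_j:=(\xi_j-\xi_i)/2$. Let $D_j\subset\Sp$ be the open disc of radius $\rho_0$ about $n_j$, and put $S_0:=\Sp\setminus\bigcup_jD_j$. Fix a smooth $\zeta\ge0$, not identically zero, supported in $S_0$.

For $\xi$ near $\xi_i$, the surface $\Sigma_r$ is a normal graph over the part of $S_\xi$ parametrized by $S_0$. Call its height $u_{r,\xi}$. The maps $\xi\mapsto\int\zeta u_{r,\xi}\,x$ converge in $C^1$ to a map which vanishes at $\xi_i$ and has differential $-\int\zeta\,x\otimes x$ there. Hence there are $\xi^r\to\xi_i$ such that $u:=u_{r,\xi^r}$ satisfies $\int\zeta u\,x=0$. The function $u$ extends to every compact subset of $\Sp\setminus\{n_j\}$ once $r$ is small, and it tends to $0$ smoothly there. Put
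$$
\mu_r:=\sup_{S_0}|u|+|F_r(\xi^r)| .
$$
We have $\mu_r\to0$. Assume that $\mu_r>0$ along a subsequence.

\emph{Step 1: a lower bound for $u$.} On $\overline{D_j}$ let $\theta:=2\rho_0^2-\dist(\cdot,n_j)^2$. Then $\rho_0^2\le\theta\le2\rho_0^2$ and $(\Delta+2)\theta\le-3$. Let $T_t$ be the normal graph of $-t\theta$ over the corresponding cap of $S_{\xi^r}$. There is a fixed $t_0>0$ such that, for small $r$,
\begin{equation}\label{bar}
\HH(T_t)\le|F_r(\xi^r)|-2t\qquad\mbox{for }0\le t\le t_0 .
\end{equation}
By Lemma \ref{l:comp}, $T_{t_0}\subset\Omega_r$ for small $r$. Let $t_*$ be the infimum of those $t\ge0$ for which $T_{t'}\subset\Omega_r$ for all $t'\in[t,t_0]$.

Suppose that $t_*>\mu_r/\rho_0^2$. Then $T_{t_*}$ meets $\Sigma_r$. It does not do so along its boundary, because $|u|\le\mu_r$ on $\partial D_j$. So the two surfaces are tangent at an interior point. Their outer normals agree at that point, since the caps with $t>t_*$ lie in $\Omega_r$. Comparison gives $\HH(T_{t_*})\ge\HH(\Sigma_r)=0$ there, which contradicts \eqref{bar}.

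Thus $t_*\le\mu_r/\rho_0^2$. The graph of $u$ lies in $\partial\Omega_r$, so it avoids the caps with $t_*<t\le t_0$. Therefore $u\ge-2\mu_r$ on each compact subset of $\Sp\setminus\{n_j\}$, for small $r$.

\emph{Step 2: the limit.} Subtracting the equations of $\Sigma_r$ and $S_{\xi^r}$ gives a linear equation $L_ru=F_r(\xi^r)\cdot x$. The coefficients of $L_r$ converge to those of $\Delta+2$, locally smoothly away from the points $n_j$. Harnack's inequality, applied to $u+2\mu_r$, shows that $u/\mu_r$ is locally bounded. Along a subsequence, $(u,F_r(\xi^r))/\mu_r$ converges to a pair $(\tilde u,\tilde F)$ with
$$
(\Delta+2)\tilde u=\tilde F\cdot x\ \mbox{ on }\Sp\setminus\{n_j\},\qquad\tilde u\ge-2,\qquad\int\zeta\tilde u\,x=0,\qquad\sup_{S_0}|\tilde u|+|\tilde F|=1 .
$$

We now use B\^ocher's theorem, in the form given in \cite{BL}. It states that a function which is bounded below and solves such an equation in a punctured disc is integrable, and solves the equation across the puncture up to a nonnegative Dirac mass. Precisely,
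$$
-(\Delta+2)\tilde u+\tilde F\cdot x=2\pi\sum_j\alpha_j\delta_{n_j},\qquad\alpha_j\ge0 .
$$
Testing with $x$ gives
\begin{equation}\label{bal2}
-\tfrac43\tilde F=\sum_j\alpha_j(\xi_i-\xi_j).
\end{equation}
If $\tilde F$ and all the $\alpha_j$ vanished, then $\tilde u$ would be linear. The orthogonality condition would force $\tilde u=0$, against the normalization. So they do not all vanish.

In case (i) we have $\mu_r>0$ and $-\tilde F=|\tilde F|v$, so \eqref{bal2} is the required relation. In case (ii) there are no points $n_j$, and \eqref{bal2} gives $\tilde F=0$, a contradiction. Hence $\mu_r=0$ for small $r$, which proves (ii).
\end{proof}

\section{Critical points of the Kirchhoff--Routh type functional $\FF_\Gamma$}

We begin with the obstruction to balancing.

\begin{pro}\label{p:obs}
Let $\xi_1,\dots,\xi_N\in\R^3$ be distinct points.
\begin{itemize}
\item[(i)] No nonzero vector is sustained at all of these points.
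\item[(ii)] Let $Q$ be invertible, and assume that $Q\xi_i$ is sustained at $\xi_i$ whenever $\xi_i\ne0$. Then all the $\xi_i$ lie in $V_+$.
\end{itemize}
\end{pro}

\begin{proof}
Given a vector $w$, consider the points $\xi_j$ that maximize $w\cdot\xi_j$, and let $\xi_i$ be one of largest norm among them. We claim that no vector $v$ with $v\cdot w<0$ is sustained at $\xi_i$.

Take the scalar product of \eqref{sus} with $w$. The left side is nonpositive and each term on the right is nonnegative. So $\kappa=0$, and $\alpha_j=0$ unless $\xi_j$ is also a maximizer. For the other maximizers we have $|\xi_j|\le|\xi_i|$, and hence $(\xi_i-\xi_j)\cdot\xi_i>0$. The scalar product of \eqref{sus} with $\xi_i$ now shows that all the $\alpha_j$ vanish. This proves the claim.

For (i), apply the claim with $w=-v$. For (ii), let $\pi$ be the orthogonal projection onto $V_+^\perp$. Suppose that some $\pi\xi_j$ is nonzero, and let $w$ be one of largest norm among the vectors $\pi\xi_j$. Every maximizer of $w\cdot\xi_j$ satisfies $\pi\xi_j=w$. Thus $\xi_i\neq0$ and $w\cdot Q\xi_i=Q(w,w)<0$, which contradicts the claim.
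\end{proof}

In particular, admissible critical points of $\FF_\Gamma$ lie in $V_+$. When $\dim V_+\le1$, their graph is therefore a path or a single vertex. The next proposition shows that two positive eigenvalues allow any number of cycles.

\begin{pro}\label{p:crit}
Let $Q$ be invertible, with orthonormal eigenvectors $e_1,e_2,e_3$.
\begin{itemize}
\item[(i)] Assume $q_1>\max(0,q_2)$, and let $\Gamma$ be the path with $k\ge2$ vertices. Then $\FF_\Gamma$ has a non degenerate admissible critical point.
\item[(ii)] Assume $q_1>q_2>\max(0,q_3)$, and let $\Gamma$ be the ladder with $k\ge1$ rungs. Then $\FF_\Gamma$ has a non degenerate admissible critical point.
\end{itemize}
\end{pro}

\begin{proof}
On functions on $\{1,\dots,k\}$ define
$$
(\mathcal D_kv)_j:=\tfrac12j(k-j)(v_j-v_{j+1})+\tfrac12(j-1)(k-j+1)(v_j-v_{j-1}).
$$
The coefficients of $v_0$ and $v_{k+1}$ vanish, so this is well defined. The operator $\mathcal D_k$ sends $j^l$ to $\frac12l(l+1)j^l$ plus a polynomial of lower degree. Its eigenvalues are therefore $\frac12l(l+1)$ for $0\le l\le k-1$, that is, $0,1,3,6,\dots$. The sequence $t_j:=2j-k-1$ satisfies $\mathcal D_kt=t$.

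At a critical point of $\FF_\Gamma$, let $(\Lambda v)_i:=\sum_j\omega_{ij}(v_i-v_j)$. A pair $(v,\dot\omega)$ lies in the kernel of the Hessian exactly when
\begin{equation}\label{ker}
(\xi_i-\xi_j)\cdot(v_i-v_j)=0\ \mbox{ for }\{i,j\}\in E,\qquad Qv_i-(\Lambda v)_i=\sum_j\dot\omega_{ij}(\xi_i-\xi_j).
\end{equation}
We write $v^l$ for the component of $v$ along $e_l$.

(i) Take $\xi_j=t_je_1$ and $\omega_{j,j+1}=\frac12q_1j(k-j)$. Then $\Lambda=q_1\mathcal D_k$, so \eqref{bal} holds, and the critical point is admissible.

Let $(v,\dot\omega)$ solve \eqref{ker}. The constraints show that $v^1$ is constant. Summing the first components over the vertices gives $v^1=0$. Then $\dot\omega=0$, by induction from one end of the path. For $l=2,3$ we have $(q_l-q_1\mathcal D_k)v^l=0$. Since $q_l\ne0$ and $q_l<q_1$, this gives $v^l=0$.

(ii) Take $\xi_{j,\pm}=t_je_1\pm e_2$. Put $\omega=\frac12q_1j(k-j)$ on the two rail edges from $j$ to $j+1$, and $\omega=\frac12q_2$ on every rung. Then
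$$
\Lambda=q_1\mathcal D_k\otimes I+I\otimes q_2\mathcal D_2,
$$
so \eqref{bal} holds. Non adjacent centers are at distance at least $2\sqrt2$, so the critical point is admissible. We examine the three components of a solution of \eqref{ker}.

The constraints show that $v^1$ is constant along each rail. Summing the first components along each rail gives $(q_1-q_2\mathcal D_2)v^1=0$. Hence $v^1=0$, and then $\dot\omega=0$ on the rails.

The constraints also show that $v^2$ takes the same value at the two ends of each rung. Adding the second components at these two ends gives $(q_2-q_1\mathcal D_k)v^2=0$. Since $0<q_2<q_1$, we get $v^2=0$, and then $\dot\omega=0$ on the rungs.

Finally, $(q_3-\Lambda)v^3=0$. The spectrum of $\Lambda$ lies in $\{0\}\cup[q_2,\infty)$, which does not contain $q_3$. So $v^3=0$.
\end{proof}

\section{Proof of the main results}

\subsection*{Proof of Theorem \ref{t:1}}

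First center the chart at a point $p_r\in\Sigma_\lambda$. The rescaled surfaces then lie in a fixed ball. Suppose that $|\nabla K(p_r)|/r\to\infty$ along a subsequence. We may assume that $\nabla K(p_r)/|\nabla K(p_r)|\to v$ and that Lemma \ref{l:comp} applies. By \eqref{force}, uniformly for bounded $\xi$,
$$
F_r(\xi)=-\frac\e r\big(\nabla K(p_r)+O(r)\big).
$$
Hence $-F_r(\xi)/|F_r(\xi)|\to v$. By Proposition \ref{p:arb}, the vector $v$ is sustained at every center. This contradicts Proposition \ref{p:obs}(i). Therefore $\nabla K(p_r)=O(r)$, which proves (i).

If $p$ is non degenerate, it follows that $\dist(p_r,p)=O(r)$. We may then center the chart at $p$ and apply Lemma \ref{l:comp} again. By \eqref{forceQ} and Proposition \ref{p:arb}, the vector $Q\xi_i$ is sustained at $\xi_i$ whenever $\xi_i\ne0$. Proposition \ref{p:obs}(ii) gives (ii).

If $p$ is a non degenerate local maximum, then $V_+=\{0\}$. So $N=1$ for every convergent subsequence. By Proposition \ref{p:arb}(ii), the rescaled surface equals $S_{\xi^r}$, with $F_r(\xi^r)=0$ and $\xi^r\to0$. This surface is $\Sigma_\lambda^0$, which proves (iii). \qed

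\subsection*{Proof of Theorem \ref{t:2}}

Choose $m_0>\max_{e,\pm}\sup_{\mathcal O}|R_e^\pm|$. By Propositions \ref{p:red} and \ref{p:exp}, the continuous maps
$$
\mathcal G_r(\Theta):=\e^{-1}\big((B_ib_i)_i,\,c,\,\beta\big)
$$
converge uniformly on $\mathcal M$, as $r\to0$, to
$$
\mathcal G(\Theta):=\Big(-\tfrac{4\pi}3\partial_\xi\FF_\Gamma(\xi^\circ,\omega),\ R(\xi^\circ,\omega)-m,\ c_0\sigma\Big).
$$
The domain and the target both have dimension $3N+4|E|$.

Replacing $R$ by $tR$, with $0\le t\le1$, gives a homotopy without zeros on $\partial\mathcal M$. At $t=0$ the map is a product of diffeomorphisms, each having an interior zero. So $\mathcal G$ has Brouwer degree $\pm1$. Consequently $\mathcal G_r$ has a zero $\Theta_r$ for every small $r$.

At $\Theta_r$ all the multipliers vanish, so $\HH(\Sigma_\varphi)=0$. The surface $\Sigma_\varphi$ is smooth by elliptic regularity and embedded by Proposition \ref{p:red}. It is connected and has genus $|E|-N+1$. Every limit of $\Theta_r$ is a zero of $\mathcal G$, so $(\xi^\circ,\omega)\to(\bar\xi,\bar\omega)$. The stated convergence follows from the construction of $\Sigma$, the bound \eqref{red} and elliptic estimates. \qed

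\subsection*{Proof of Corollaries \ref{c:1} and \ref{c:4}}

Combine Theorem \ref{t:2} with Proposition \ref{p:crit}. The path gives genus zero. The ladder with $k$ rungs has $2k$ vertices and $3k-2$ edges, so it gives genus $k-1$. This proves Corollary \ref{c:1}.

At a critical point of $h$, the Hessian of $2\log h$ is a positive multiple of the Hessian of $h$. Corollary \ref{c:4} is therefore a special case of Corollary \ref{c:1}(ii) in case (B). \qed

\subsection*{Proof of Corollary \ref{c:2}}

Let $p$ be a local maximum, and let $U$ be a compact neighborhood of $p$ containing no other critical point of $K$. Suppose that the Alexandrov property fails in $U$. Then there are solutions $\Sigma_\lambda\ne\Sigma^0_\lambda$ in $U$, with $\lambda\to\infty$ and $\lambda\diam\Sigma_\lambda$ bounded. A subsequence converges to a point, which is $p$ by Theorem \ref{t:1}(i). This contradicts Theorem \ref{t:1}(iii).

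If $p$ is not a local maximum, then $q_1>\max(0,q_2)$. The chains of Corollary \ref{c:1}(i) then violate the property. \qed

\subsection*{Proof of Corollary \ref{c:3}}

Consider the metrics whose scalar curvature has a critical point at which the Hessian has three distinct positive eigenvalues. They form an open set, and Corollary \ref{c:1}(ii) applies to each of them. It remains to show that this set is dense.

Given $g$, let $p$ be a minimum point of $\Scal_g$. Use normal coordinates at $p$ in which the Hessian of $\Scal_g$ is diagonal, with decreasing entries. Let $P:=\mathrm{diag}(3,2,1)$. The Euclidean Laplacian $\Delta_0$ maps homogeneous quartic polynomials onto quadratic ones. So there is $f\in C^\infty(M)$ which near $p$ is a homogeneous quartic satisfying $-4\Delta_0f=\frac12P(X,X)$. For $t>0$ we obtain
$$
\Scal_{e^{2tf}g}=e^{-2tf}\big(\Scal_g-4t\Delta_gf-2t^2|\nabla f|^2\big)=\Scal_g+\tfrac t2P(X,X)+O(|X|^3).
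$$
Thus $p$ remains a critical point, and the Hessian increases by $tP$. Its eigenvalues are now positive and distinct. Letting $t\to0$ proves density. \qed

\section{Appendix}

We parametrize the catenoid $\mathsf C$ by $(\cosh t\cos\vartheta,\cosh t\sin\vartheta,t)$. Then $|y|=\cosh t$, $\nu'=y/|y|^2$, $\nu_3=-\tanh t$, and
$$
L_{\mathsf C}=\cosh^{-2}t\,\big(\partial_t^2+\partial_\vartheta^2+2\cosh^{-2}t\big).
$$

\begin{lem}\label{l:jac}
The solutions of $L_{\mathsf C}\varphi=0$ with $|\varphi|\le C|y|^\delta$ form the space
$$
\mathcal J:=\mathrm{span}\{\nu_1,\ \nu_2,\ \nu_3,\ 1-t\tanh t\}.
$$
\end{lem}

\begin{proof}
Expand $\varphi$ in a Fourier series in $\vartheta$. Each coefficient is $O(e^{\delta|t|})$. In the mode $0$ the solutions are spanned by $\tanh t$ and $1-t\tanh t$. In the modes $\pm1$ they are spanned by $1/\cosh t$ and $\sinh t+t/\cosh t$, and the second function grows like $e^{|t|}$. In the modes $\pm k$, with $k\ge2$, they are spanned by $e^{\pm kt}(k\mp\tanh t)$. Every nonzero combination of these two grows like $e^{k|t|}$ at one end. Since $\delta<1$, the lemma follows.
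\end{proof}

\begin{lem}\label{l:comp}
Let $\Sigma_r=\partial\Omega_r$ be closed embedded surfaces in a fixed ball of $\R^3$, with $\HH(\Sigma_r)=0$ and $r\to0$. Along a subsequence, there are $N\ge1$ disjoint open unit balls $B_1(\xi_i)$ with the following properties.
\begin{itemize}
\item[(i)] Every compact subset of $\bigcup_iB_1(\xi_i)$ lies in $\Omega_r$ for small $r$.
\item[(ii)] $\Sigma_r$ converges to $\bigcup_i\partial B_1(\xi_i)$ in the Hausdorff sense, and smoothly with multiplicity one away from the contact points.
\end{itemize}
\end{lem}

\begin{proof}
Areas, volumes and distances on $\Omega_r$ refer to $g_r$. The first variation formula for the position vector field, together with the divergence theorem, gives
$$
|\Sigma_r|=(3+o(1))\,|\Omega_r| .
$$
The volumes are bounded above. By the isoperimetric inequality they are also bounded below. So we may assume that $|\Sigma_r|\to\mathsf a\in(0,\infty)$ and $|\Omega_r|\to\mathsf a/3$.

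Let $d_r$ be the distance to $\Sigma_r$ in $\Omega_r$, extended by zero. For $P\in\Sigma_r$, let $\tau(P)$ be the cut time of the inner normal geodesic from $P$. Let $J(P,s)$ be the Jacobian of the normal exponential map. The Riccati equation gives $(\sqrt J)''\le o(1)\sqrt J$ for $s<\tau$, with $\sqrt J=1$ and $(\sqrt J)'=-1+o(1)$ at $s=0$. Hence, uniformly in $P$,
$$
\tau\le1+o(1),\qquad J\le(1-s)^2+o(1).
$$
On the other hand,
$$
\int_{\Sigma_r}\int_0^{\tau}J\,ds=|\Omega_r|=|\Sigma_r|\int_0^1(1-s)^2\,ds+o(1).
$$
So the upper bounds are asymptotically attained in the integral sense. This has two consequences:
\begin{itemize}
\item[(a)] for $0\le t<1$, we have $|\{d_r>t\}|\to\frac{\mathsf a}3(1-t)^3$;
\item[(b)] for each $\varsigma>0$, the normal segments with $\tau\le1-\varsigma$ sweep out a volume that tends to zero.
\end{itemize}

Along a subsequence, $d_r$ converges uniformly to a $1$-Lipschitz function $d$ with values in $[0,1]$. By (a), $d\not\equiv0$. Put $Z:=\{d=1\}$.

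Let $0<d(X)<1$ and $0<\varsigma<1-d(X)$. By (b), there are points $X_r\to X$ lying on normal segments with $\tau>1-\varsigma$. The point at time $1-\varsigma$ on such a segment has $d_r=1-\varsigma$, and it lies at distance $1-\varsigma-d_r(X_r)$ from $X_r$. Letting $r\to0$ and then $\varsigma\to0$, we see that $Z\neq\emptyset$ and $\dist(X,Z)\le1-d(X)$. Together with the Lipschitz bound, this gives
$$
d=\big(1-\dist(\cdot,Z)\big)_+ .
$$
By (a), the $s$-neighborhood of $Z$ has volume $\frac{\mathsf a}3s^3$ for almost every $s\in(0,1)$. By monotonicity the same holds for every $s\in(0,1]$. Taking $s$ small shows that $Z$ is finite, with $N=\mathsf a/4\pi$ points. Taking $s=1$ shows that the unit balls about these points are disjoint. Statement (i) follows from the uniform convergence of $d_r$.

Since the volumes converge, $\Omega_r$ tends in $L^1$ to the union of these balls. Since $|\Sigma_r|\to4\pi N$, the area measures of $\Sigma_r$ converge to the area measure of the union of the spheres, with multiplicity one. The mean curvatures are bounded, so the monotonicity formula gives Hausdorff convergence.

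Finally we use Allard's theorem \cite{All}. It states that a surface with bounded mean curvature, whose area ratio in a small ball centered on it is close enough to one, is a single $C^{1,\alpha}$ graph with uniform bounds in a smaller ball. It applies near every point of the limit other than the contact points. The Schauder estimates then give smooth convergence, which proves (ii).
\end{proof}

\end{document}
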